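\documentclass{amsart}

\usepackage{enumerate}
\usepackage{amssymb}
\usepackage{amsthm}

\title{A note on inverse limits of entire maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{definition}
\newtheorem{bigtheorem}{Theorem}
\renewcommand{\thebigtheorem}{\Alph{bigtheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Sep}{\mathfrak{S}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\Int}{\operatorname{int}}

\begin{document}

\keywords{entire map, inverse limit, Fr\'echet algebra, automatic continuity, polynomial convexity}
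\subjclass[2020]{Primary 32H02, 46H40; Secondary 32E30, 32M17}

\begin{abstract} We construct an inverse sequence of entire maps $\C^{n+1}\rightarrow\C^n$ whose limit is empty, solving a problem of Dixon and Esterle. It follows that characters of Fr\'echet algebras are continuous even in the absence of commutativity. More generally, any homomorphism from a Fr\'echet algebra to a Banach algebra has bounded spectral radius on a neighborhood of zero.
\end{abstract}

\maketitle

\section{Introduction}

In a complete metric space one can often solve infinitely many nested equations $y_n=T_n(y_{n+1})$ at once, and a discontinuous homomorphism then carries the solution to a target in which there ought to be none. For Fr\'echet algebras such arguments go back to Arens \cite{Ar}. For groups they were organized by Conner and Corson \cite{CC}, who take $T_n(y)=h_ny^{m_n}$ and exclude solutions by means of a \emph{limiting sequence pair}. This is an exhaustion of the target together with a sequence of power maps, where the $j$-th map sends no nontrivial element into the $j$-th set and the earlier maps preserve the complement of that set. In 1986 Dixon and Esterle \cite{DE} showed that if some Fr\'echet algebra has a discontinuous character, then every system
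\begin{equation}\label{system}
z_n=F_n(z_{n+1}),\qquad F_n:\C^{p_{n+1}}\rightarrow\C^{p_n}\text{ entire},\qquad n\in\N
\end{equation}
has a solution. They left open whether there is any such system without a solution (see also \cite{E1}, \cite{E2}). We produce one by a holomorphic construction which resembles a limiting sequence pair.

Throughout, $\N=\{1,2,\ldots\}$ and $|\cdot|$ is the maximum norm. Let $(D_j)_j$ be a sequence of subsets of $\C^d$. A \emph{limiting system} over $(D_j)_j$ consists of entire maps $W_k:\C^d\times\C^2\rightarrow\C^2$ and positive numbers $r_{k,j}$, $1\leq k\leq j$, such that for all $j\in\N$, $\zeta\in D_j$ and $w\in\C^2$:

\begin{enumerate}
\item $r_{1,j}\geq|\zeta|+1$
\item $|W_j(\zeta,w)|\geq r_{j,j}$
\item if $k<j$ and $|w|\geq r_{k+1,j}$ then $|W_k(\zeta,w)|\geq r_{k,j}$
\end{enumerate}

\noindent Conditions (2) and (3) resemble the two properties of power maps mentioned above. They ensure that the equations $w_k=W_k(\zeta,w_{k+1})$ force $|w_1|\geq|\zeta|+1$ whenever $\zeta\in\bigcup_jD_j$. It turns out that $\C^d$ is covered by two sequences carrying limiting systems, however large $d$ may be. Nested equations can therefore do the work of a map $f:\C^4\rightarrow\C^4$ with $|f(\zeta)|\geq|\zeta|+1$, although no entire map has this property. In Section \ref{proofA} this leads to our main result:

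\begin{bigtheorem}\label{empty} For every sequence of natural numbers $p_n\rightarrow\infty$ there are entire maps $F_n:\C^{p_{n+1}}\rightarrow\C^{p_n}$ for which \eqref{system} has no solution. That is, $\varprojlim(\C^{p_n},F_n)=\emptyset$.
\end{bigtheorem}

When every $p_n$ is $1$ a solution always exists, as a consequence of Picard's theorem. We do not decide the case of a constant dimension $p\geq2$ (see Section \ref{conclusion}). The proof borrows from Kusakabe's work on Oka manifolds \cite{K1}, \cite{K2} and from that of Forstneri\v c and Wold \cite{FW}, but the only results it assumes are the basic facts on polynomial convexity.

A \emph{Fr\'echet algebra} is a complete Hausdorff complex algebra, not necessarily commutative or unital, whose topology is defined by countably many submultiplicative seminorms. A \emph{character} is a nonzero algebra homomorphism to $\C$. In Section \ref{proofBC} we combine Theorem \ref{empty} with the argument of Dixon and Esterle to get:

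\begin{bigtheorem}\label{characters} Every character of a Fr\'echet algebra, commutative or not, is continuous.
\end{bigtheorem}

The commutative case is the question of Michael \cite{M}, and the noncommutative case is considered in \cite{DE}. One cannot pass from the second to the first by abelianizing, since a character need not a priori vanish on the closure of the commutator ideal. Finitely generated commutative algebras were treated in \cite{Ar}. Algebras of holomorphic functions on arbitrary Stein spaces were treated by Benoist \cite{B}, also with the help of Oka theory. A positive answer was announced in \cite{L}, but the later survey \cite{E2} regards the problem as unsolved. Positive answers are also announced in Patel's preprints \cite{P1} (noncommutative) and \cite{P2} (commutative). We have been unable to verify \cite{P1}; its Lemma 2.3, for instance, identifies two Banach algebras whose character spaces are a disc and an infinite product of discs. None of these announcements is used here, and we know of no way to recover Theorem \ref{empty} from Theorem \ref{characters}.

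With a second use of nested equations the target $\C$ can be replaced by any Banach algebra. We write $\rho$ for the spectral radius.

\begin{bigtheorem}\label{spectral} If $\theta$ is a homomorphism from a Fr\'echet algebra $A$ to a Banach algebra, then there is a continuous seminorm $\nu$ on $A$ such that $\rho(\theta(a))\leq\nu(a)$ for all $a\in A$.
\end{bigtheorem}

When $A$ is a Banach algebra this is the elementary inequality $\rho(\theta(a))\leq\|a\|$, on which much of automatic continuity theory rests. Some consequences are listed in Corollary \ref{consequences}, and Section \ref{conclusion} records what remains open.

\section{Proof of Theorem \ref{empty}}\label{proofA}

The covering by two sequences is Lemma \ref{twocolors}, and limiting systems are built in Propositions \ref{onemap} and \ref{limiting}. We begin with some background, for which see \cite{S}. A compact set $K\subseteq\C^m$ is \emph{polynomially convex} if each $x\notin K$ is separated from $K$ by a polynomial $q$, in the sense that $|q(x)|>\max_K|q|$. Compact convex sets, unions of two disjoint compact convex sets, and products of polynomially convex sets are polynomially convex. The Oka--Weil theorem states that a function holomorphic near a polynomially convex set $K$ is a uniform limit of polynomials on $K$. Since $K$ has arbitrarily small polynomially convex neighborhoods, first derivatives can be approximated at the same time. By a \emph{box} in $\C^m=\mathbb{R}^{2m}$ we mean a product of $2m$ nondegenerate compact intervals.

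\begin{lemma}\label{shrink} Let $L_1,\ldots,L_n$ be pairwise disjoint compact sets with polynomially convex union. If each $K_i\subseteq L_i$ is polynomially convex then so is $K=\bigcup_iK_i$.
\end{lemma}

\begin{proof} It is enough to separate a point $x\in L_i\setminus K_i$ from $K$. Take a polynomial $q$ with $q(x)=1$ and $|q|<\frac12$ on $K_i$. The function which is $q$ near $L_i$ and $0$ near the other $L_j$ can be approximated within $\frac14$ on $\bigcup_jL_j$ by a polynomial, and this polynomial separates $x$ from $K$.
\end{proof}

\begin{definition} A sequence $(D_j)_j$ of nonempty compact convex subsets of $\C^d$ is \emph{admissible} if its terms are pairwise disjoint and every union of finitely many terms is polynomially convex.
\end{definition}

An admissible sequence is not required to be locally finite, and the next lemma depends on this freedom.

\begin{lemma}\label{twocolors} There are two admissible sequences whose terms together cover $\C^d$.
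\end{lemma}

\begin{proof} Start with a box $P_0$, and obtain $P_n$ from $P_{n-1}$ by moving one face outward a distance $1$, running through the $4d$ faces cyclically. Then $\bigcup_nP_n=\C^d$. Let $\ell_n$ be the real affine function with $P_{n-1}=P_n\cap\{\ell_n\leq0\}$ and $\max_{P_n}\ell_n=1$. The set $P_n\setminus P_{n-1}$ is the union of the boxes
$$P_{n,k}=P_n\cap\{2^{-k}\leq\ell_n\leq2^{1-k}\},\qquad k\in\N.$$
Let one family consist of $P_0$ and all $P_{n,k}$ with $k$ odd, and the other of all $P_{n,k}$ with $k$ even.

Take finitely many members of one family. List them with $P_0$ first if it occurs, then by increasing $n$, and for equal $n$ by decreasing $k$. The sets listed before $P_{n,k}$ all lie in $\{\ell_n\leq2^{-k-1}\}$, so the convex hull $L$ of their union is disjoint from $P_{n,k}$. In particular the members of a family are pairwise disjoint. Applying Lemma \ref{shrink} to the pair $L$, $P_{n,k}$, we see by induction along the list that the union is polynomially convex. So any enumeration of either family is admissible.
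\end{proof}

The following lemma is a special case of the Oka principle for complements of convex sets \cite{K2}. We give a direct proof in the spirit of \cite{K1}, using Proposition \ref{straighten} from the appendix.

\begin{lemma}\label{push} Let $(D_j)_j$ be admissible in $\C^d$, let $r_1,\ldots,r_n>0$, let $Q\subseteq\C^d$ be compact and let $C\subseteq C'$ be boxes in $\C^2$. Suppose that $f:\C^d\times\C^2\rightarrow\C^2$ is a polynomial map with $|f|>r_j$ on $D_j\times\partial C$ for all $j\leq n$. Then $f$ can be approximated uniformly on $Q\times C$ by polynomial maps $g$ with $|g|>r_j$ on $D_j\times(C'\setminus\Int C)$ for all $j\leq n$.
\end{lemma}

\begin{proof} Enlarge $Q$ to contain $D_1,\ldots,D_n$. We can pass from $C$ to $C'$ by moving one face at a time, and strict inequalities on compact sets survive sufficiently close approximation. So we may assume that $C=\{w\in C'\mid\re\lambda(w)\leq0\}\neq C'$, where $\lambda$ is a complex affine function of one of the coordinates.

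Write $x=(\zeta,w)$ and put $Z_j=D_j\times\{w\in C'\mid\re\lambda(w)=0\}$. The union of $Z_1,\ldots,Z_n$ is a product of polynomially convex sets, and $|f|>r_j$ on $Z_j$. Proposition \ref{straighten} gives bijections $\Theta_x$ of $\C^2$, with $\Theta_x(u)$ and $\Theta_x^{-1}(u)$ polynomial in $(x,u)$, such that $\Theta_x(f(x))=0$ for all $x$, while $\Theta_x(u)$ has nonzero first coordinate if $x\in Z_j$ and $|u|\leq r_j$. By compactness there are $\delta,M>0$ such that for $j\leq n$, $x\in D_j\times C'$ and $|u|\leq r_j$:

\begin{enumerate}[(i)]
\item $\Theta_x(u)$ has nonzero first coordinate if $0\leq\re\lambda(w)\leq\delta$
\item $|\Theta_x(u)|<M$
\end{enumerate}

By Runge's theorem there is a polynomial $q$ in one variable which is as small as we please on $\lambda(C)$ and has $|q|>M$ on $\{z\in\lambda(C')\mid\re z\geq\delta\}$. Define
$$g(x)=\Theta_x^{-1}\big(0,q(\lambda(w))\big).$$
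As $\Theta_x^{-1}(0)=f(x)$, the map $g$ is as close as we please to $f$ on $Q\times C$. In particular we may assume $|g|>r_j$ on $D_j\times\partial C$. The other points of $D_j\times(C'\setminus\Int C)$ satisfy $\re\lambda(w)>0$. If $|g(x)|\leq r_j$ at such a point, then $u=g(x)$ violates (i) when $\re\lambda(w)\leq\delta$ and violates (ii) when $\re\lambda(w)\geq\delta$.
\end{proof}

\begin{proposition}\label{onemap} Let $(D_j)_j$ be admissible in $\C^d$ and let $r_1,r_2,\ldots>0$. There are an entire map $W:\C^d\times\C^2\rightarrow\C^2$ and numbers $R_2,R_3,\ldots>0$ such that
\begin{enumerate}[(a)]
\item $|W(\zeta,w)|\geq r_1$ whenever $\zeta\in D_1$
\item $|W(\zeta,w)|\geq r_j$ whenever $j\geq2$, $\zeta\in D_j$ and $|w|\geq R_j$
\end{enumerate}
\end{proposition}

\begin{proof} Let $Q_1\subseteq Q_2\subseteq\cdots$ be closed balls about the origin which exhaust $\C^d$, with $D_n\subseteq Q_n$. We shall choose numbers $s_n$ with $s_{n+1}\geq s_n+1$, boxes $C_n=[-s_n,s_n]^4\subseteq\C^2$, and polynomial maps $f_n:\C^d\times\C^2\rightarrow\C^2$ such that
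\begin{equation}\label{stage}
|f_n|>r_1\text{ on }D_1\times C_n,\qquad|f_n|>r_j\text{ on }D_j\times(C_n\setminus\Int C_j)\text{ for }2\leq j\leq n,
\end{equation}
and such that $|f_{n+1}-f_n|<2^{-n}$ on $Q_n\times C_n$. Note that $|w|\leq\sqrt2s_n$ on $C_n$ and $|w|\geq s_n$ on $\partial C_n$.

Let $s_1=1$ and let $f_1$ be a large constant. Suppose that $s_n$ and $f_n$ have been chosen. By the Oka--Weil theorem there is a polynomial $\gamma$ on $\C^d$ with $|\gamma|<\frac12$ on $D_1\cup\cdots\cup D_n$ and $|\gamma|>2$ on $D_{n+1}$. Now choose $s_{n+1}\geq s_n+1$ so large that $|\gamma(\zeta)||w|\leq\frac12s_{n+1}$ on $Q_n\times C_n$. Lemma \ref{push}, applied to $C_n\subseteq C_{n+1}$, gives a polynomial map $g$ which has $|g-f_n|<2^{-n}$ on $Q_n\times C_n$ and satisfies the inequalities required of $f_{n+1}$ over $D_1,\ldots,D_n$. Put
$$f_{n+1}(\zeta,w)=g(\zeta,w)+\left(\frac{\gamma(\zeta)}{s_{n+1}}\right)^N(w_1^N,w_2^N),$$
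where $w=(w_1,w_2)$. The added term has norm $(|\gamma(\zeta)||w|/s_{n+1})^N$. This is at most $2^{-N}$ on $Q_n\times C_n$, at most $2^{-N/2}$ on $D_j\times C_{n+1}$ for $j\leq n$, and at least $2^N$ on $D_{n+1}\times\partial C_{n+1}$. Hence $f_{n+1}$ is as required once $N$ is large.

The maps $f_n$ converge uniformly on compact sets to an entire map $W$. Letting $n\rightarrow\infty$ in \eqref{stage} gives (a), and gives (b) with $R_j=2s_j$.
\end{proof}

\begin{proposition}\label{limiting} There is a limiting system over every admissible sequence.
\end{proposition}

\begin{proof} Let $r_{1,j}=1+\max_{\zeta\in D_j}|\zeta|$. Given the numbers $(r_{k,j})_{j\geq k}$, apply Proposition \ref{onemap} to these numbers and the admissible sequence $(D_j)_{j\geq k}$. Call the resulting map $W_k$, and for $j>k$ let $r_{k+1,j}$ be the number which (b) attaches to $D_j$. Then (a) gives condition (2) and (b) gives condition (3).
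\end{proof}

Next comes the analogue of \cite[Lemma 2.2]{CC}.

\begin{lemma}\label{growth} There are entire maps $G_k:\C^4\times\C^4\rightarrow\C^4$, $k\in\N$, such that if $\zeta,v_1,v_2,\ldots\in\C^4$ satisfy $v_k=G_k(\zeta,v_{k+1})$ for all $k$, then $|v_1|\geq|\zeta|+1$.
\end{lemma}

\begin{proof} Cover $\C^4$ by admissible sequences $(D_j)_j$ and $(D_j')_j$, and take limiting systems over them with maps $W_k$ and $W_k'$. For $v=(w,w')\in\C^2\times\C^2$ let
$$G_k(\zeta,v)=\big(W_k(\zeta,w),W_k'(\zeta,w')\big).$$
Suppose that $\zeta$ and $v_k=(w_k,w_k')$ satisfy the equations. By symmetry we may assume that $\zeta\in D_j$ for some $j$. Since $w_j=W_j(\zeta,w_{j+1})$, condition (2) gives $|w_j|\geq r_{j,j}$. Condition (3) then gives $|w_k|\geq r_{k,j}$ for $k=j-1,\ldots,1$ in turn. By condition (1) we have $|v_1|\geq|w_1|\geq|\zeta|+1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{empty}] Consider unknowns $v_{i,k}\in\C^4$, where $i,k\in\N$, and the equations
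\begin{equation}\label{array}
v_{i,k}=G_k(v_{i+1,1},v_{i,k+1}).
\end{equation}
These have no simultaneous solution. Indeed, Lemma \ref{growth} applied to the $i$-th row gives $|v_{i,1}|\geq|v_{i+1,1}|+1$, so that $|v_{1,1}|\geq i$ for every $i$.

It remains to put \eqref{array} in the form \eqref{system}. An \emph{$n$-array} is a family $(v_{i,k})_{i+k\leq n+1}$ which satisfies \eqref{array} whenever $i+k\leq n$. Its \emph{edge} is $(v_{1,n},v_{2,n-1},\ldots,v_{n,1})\in\C^{4n}$. Each point of $\C^{4n}$ is the edge of exactly one $n$-array, whose entries are entire functions of that point: one fills in the rows in the order $i=n,n-1,\ldots,1$, and each row in order of decreasing $k$. Define $\Phi_n:\C^{4(n+1)}\rightarrow\C^{4n}$ by completing a point to an $(n+1)$-array, restricting this to an $n$-array, and taking the edge. If $z_n=\Phi_n(z_{n+1})$ for all $n$, then by uniqueness the arrays with edges $z_n$ extend one another, and their union solves \eqref{array}. This is impossible, so the theorem holds for $p_n=4n$.

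For general $p_n\rightarrow\infty$, choose integers $m(n)\rightarrow\infty$ with $m(1)=0$, $m(n+1)-m(n)\in\{0,1\}$ and $4m(n)\leq p_n$. Let $F_n$ project to the first $4m(n+1)$ coordinates, apply the identity if $m(n+1)=m(n)$ and $\Phi_{m(n)}$ otherwise, and append zeros. Here $\Phi_0$ is the map to $\C^0$. A solution for $(F_n)_n$ would give one for $(\Phi_n)_n$.
\end{proof}

\section{Proof of Theorems \ref{characters} and \ref{spectral}}\label{proofBC}

Both proofs use the diagonalization of \cite[Proposition 2.4]{CC}, which is a form of the Mittag-Leffler argument of \cite{Ar} and \cite{DE}.

\begin{lemma}\label{diagonal} Let $E_1,E_2,\ldots$ be Fr\'echet spaces. Suppose that continuous maps $T_n:E_{n+1}\rightarrow E_n$ are to be selected one after another, and that at step $n$ we are able to place $T_n(0)$ in any given neighborhood of $0$. Then the selections can be made so that the equations $y_n=T_n(y_{n+1})$ have a solution.
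\end{lemma}

\begin{proof} Let $d_i$ be a complete metric for $E_i$. Put $y_{n,n}=0$ and $y_{i,n}=T_i\circ\cdots\circ T_{n-1}(0)$ for $i<n$. At step $n$ take $T_n(0)$ so close to $0$ that $d_i(y_{i,n},y_{i,n+1})<2^{-n}$ for all $i\leq n$. Then $y_i=\lim_ny_{i,n}$ exists, and $y_i=T_i(y_{i+1})$ by continuity.
\end{proof}

The deduction of Theorem \ref{characters} is due to Dixon and Esterle. We include it to make plain that commutativity is not needed.

\begin{proof}[Proof of Theorem \ref{characters}] Let $\chi$ be a character of $A$. By adjoining an identity we may assume that $A$ is unital. For an entire function $f(z)=\sum_\alpha c_\alpha z^\alpha$ on $\C^m$ and $a\in A^m$, put $f(a)=\sum_\alpha c_\alpha a_1^{\alpha_1}\cdots a_m^{\alpha_m}$. If $\nu$ is one of the defining seminorms, this series converges with respect to $\nu$ absolutely and uniformly on each set $\{a\mid\max_i\nu(a_i)\leq M\}$. So $f:A^m\rightarrow A$ is well defined and continuous.

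Let $\lambda_i=\chi(a_i)$. Replacing the factors of a monomial by scalars one at a time, from right to left, gives
$$a_1^{\alpha_1}\cdots a_m^{\alpha_m}-\lambda^\alpha=\sum_{i=1}^mh_{\alpha,i}(a_i-\lambda_i),$$
where
$$h_{\alpha,i}=a_1^{\alpha_1}\cdots a_{i-1}^{\alpha_{i-1}}\Big(\sum_{t=0}^{\alpha_i-1}a_i^t\lambda_i^{\alpha_i-1-t}\Big)\lambda_{i+1}^{\alpha_{i+1}}\cdots\lambda_m^{\alpha_m}.$$
If $M\geq1$ bounds $\nu(1)$ and all $\nu(a_i)$ and $|\lambda_i|$, then $\nu(h_{\alpha,i})\leq kM^k$ with $k=\alpha_1+\cdots+\alpha_m$. Thus $h_i=\sum_\alpha c_\alpha h_{\alpha,i}$ converges, and $f(a)-f(\lambda)=\sum_{i=1}^mh_i(a_i-\lambda_i)$. This sum is finite, so
\begin{equation}\label{commute}
\chi(f(a))=f(\chi(a_1),\ldots,\chi(a_m)).
\end{equation}

Now suppose that $\chi$ is discontinuous, so that $\ker\chi$ is dense. Take maps $F_n:\C^{n+1}\rightarrow\C^n$ as in Theorem \ref{empty}, and define $T_n:A^{n+1}\rightarrow A^n$ by $T_n(y)=F_n(y)+b_n$ with $b_n\in(\ker\chi)^n$. By density $b_n$ can be chosen so that $T_n(0)$ is as small as we wish. Lemma \ref{diagonal} gives $y_n=F_n(y_{n+1})+b_n$ for all $n$. Applying $\chi$ in each coordinate and using \eqref{commute} we get a solution of \eqref{system}, a contradiction.
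\end{proof}

We turn to Theorem \ref{spectral}. Let $\theta:A\rightarrow B$ be a homomorphism from a Fr\'echet algebra to a Banach algebra. Adjoining identities and passing to the closure of the range does not change spectral radii. So until the theorem is proved we assume that $A$, $B$ and $\theta$ are unital and that $\theta(A)$ is dense. The \emph{separating space} $\Sep$ is the set of limits of sequences $\theta(x_n)$ with $x_n\rightarrow0$. It is a closed ideal of $B$, and by the closed graph theorem the induced map $A\rightarrow B/\Sep$ is continuous (see \cite[Chapter 5]{D}). We write $\overline b$ for the image of $b$ in $B/\Sep$, with $\Sp(\overline b)=\emptyset$ if $\Sep=B$.

Let $X=\ell^\infty(B)/c_0(B)$. This is a Banach space on which $B$ acts by left multiplication, with $\|bv\|\leq\|b\|\|v\|$. If $\lambda\in\partial\Sp(b)$ then there are unit vectors $u_n\in B$ with $(b-\lambda)u_n\rightarrow0$, so $\lambda$ is an eigenvalue of $b$ on $X$. We also use two classical results about a unital Banach algebra, both found in \cite[Sections 3.4 and 4.1]{Au}.

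\begin{itemize}
\item (Holomorphic variation of isolated spectral values) Let $b(t)$ depend holomorphically on a complex variable $t$, and let $\Delta$ be an open disc. If for each $t$ the set $\Sp(b(t))$ misses $\partial\Delta$ and meets $\Delta$ in exactly one point, then this point depends holomorphically on $t$.
\item (Gleason--Kahane--\.Zelazko) A linear functional $\varphi$ with $\varphi(b)\in\Sp(b)$ for all $b$ is a character.
\end{itemize}

The next lemma is a version of the stability lemma of Jewell and Sinclair \cite{JS}.

\begin{lemma}\label{stability} There are no sequences $(a_n)_n$ in $A$ and $(v_n)_n$ in $X$ such that $a_{n+1}\in Aa_n$, $\theta(a_{n+1})v_n=0$ and $\Sep\theta(a_n)v_n\neq0$ for all $n$.
\end{lemma}

\begin{proof} Suppose that there are, and write $a_{n+1}=c_na_n$. The linear map $x\mapsto\theta(xa_n)v_n$ is discontinuous, hence unbounded on every neighborhood of $0$. So we can apply Lemma \ref{diagonal} to maps $T_n(y)=x_n+yc_n$, choosing $x_n\in A$ small and with
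$$\|\theta(x_1a_1+\cdots+x_na_n)v_n\|>n\|v_n\|.$$
A solution satisfies $y_1a_1=x_1a_1+\cdots+x_na_n+y_{n+1}a_{n+1}$, and the image of the last term annihilates $v_n$. Hence $\|\theta(y_1a_1)\|>n$ for every $n$, which is absurd.
\end{proof}

\begin{lemma}\label{finite} Let $b\in\theta(A)$, and let $\Omega\subseteq\C$ be a connected open set which is disjoint from $\Sp(\overline b)$ and not contained in $\Sp(b)$. Then $\Sp(b)\cap\Omega$ is finite.
\end{lemma}

\begin{proof} Write $b=\theta(c)$. Suppose that $\lambda_1,\lambda_2,\ldots$ are distinct points of $\Omega\cap\partial\Sp(b)$, with eigenvectors $v_n\in X$. Since $b-\lambda_n$ is invertible modulo $\Sep$ we have $v_n\in\Sep v_n$. The elements $a_n=\prod_{i<n}(c-\lambda_i)$ now contradict Lemma \ref{stability}. Thus $\Omega\cap\partial\Sp(b)$ is finite. Its complement in $\Omega$ is connected and contains a point outside $\Sp(b)$, and so is disjoint from $\Sp(b)$.
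\end{proof}

\begin{proposition}\label{idempotent} The ideal $\Sep$ contains no nonzero idempotent.
\end{proposition}

\begin{proof} Suppose that $e_0\in\Sep$ is one. Let $P$ be an ideal of $B$ which is maximal subject to $e_0\notin P$. Then $P$ is closed, because $e_0be_0$ is invertible in $e_0Be_0$ for $b$ near $e_0$, so that $e_0$ is not in the closure of $P$. The image of $e_0$ lies in the separating space of $A\rightarrow B/P$. Replacing $B$ by $B/P$, we may assume that the ideal $I\subseteq\Sep$ generated by $e_0$ is contained in every nonzero ideal of $B$. If $e\in I$ is a nonzero idempotent then $eBe$ is simple: for a nonzero ideal $J$ of $eBe$ we have $e\in BJB$, and hence $e\in eBJBe=J$.

Call $a\in A$ \emph{active} if $I\cap B\theta(a)$ contains a nonzero idempotent. The identity is active. By Lemma \ref{stability} there is an active $a$ with the following property:

\begin{enumerate}
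\item[$(\dagger)$] if $a'\in Aa$ and $v\in X$ satisfy $\theta(a')v=0$ and $\Sep\theta(a)v\neq0$, then $a'$ is not active.
\end{enumerate}

\noindent Fix a nonzero idempotent $e\in I\cap B\theta(a)$. The closure $L$ of $\theta(Aa)$ is a left ideal of $B$ which contains $e$, and so contains $eBe$. Let $\Delta=\{z\in\C\mid|z-1|<\frac12\}$. Choose an open ball $U$ about $e$ in $L$ so small that the following hold for all $b\in U$: the set $\Sp(b)$ lies within $\frac14$ of $\{0,1\}$, the set $\Sp(\overline b)$ misses $\Delta$, and the Riesz idempotent $e_b$ belonging to $\Sp(b)\cap\Delta$ is close enough to $e$ to be conjugate to it. Then $e_b$ is a nonzero element of $I$.

Let $c\in Aa$ be such that $b=\theta(c)\in U$. The set $\Sp(b)\cap\Delta$ is nonempty, and it is finite by Lemma \ref{finite}. Take a point $\lambda$ in it and a corresponding eigenvector $v\in X$. We have $e_bbv=\lambda v\neq0$ and $e_bb\in\Sep\theta(a)$. Therefore $(\dagger)$ shows that
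\begin{equation}\label{inactive}
(c-\lambda)c\text{ is not active.}
\end{equation}
If $\mu$ were a second point of $\Sp(b)\cap\Delta$, its Riesz idempotent would lie in $I$. It would also lie in $B(b-\lambda)b$, since $(\mu-\lambda)\mu\neq0$. This contradicts \eqref{inactive}, so $\Sp(b)\cap\Delta$ is a single point $\tau(b)$.

The bounded function $\tau$ on $U\cap\theta(Aa)$ is holomorphic along complex lines in $\theta(Aa)$. By the Cauchy estimates it is Lipschitz on $U'\cap\theta(Aa)$, where $U'$ is the concentric ball of half the radius. Its continuous extension to $U'$ is again holomorphic along lines, hence holomorphic. The extension still satisfies $\tau(b)\in\Sp(b)\cap\Delta$, because the noninvertible elements form a closed set. Let $\varphi$ be the derivative of $\tau$ at $e$. For $b\in eBe$ and small $t\neq0$ the number $(\tau(e+tb)-1)/t$ belongs to the spectrum of $b$ in $eBe$, and therefore so does $\varphi(b)$. By the Gleason--Kahane--\.Zelazko theorem the simple algebra $eBe$ has a character. Thus $eBe=\C e$.

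It follows that every $x\in A$ with $\theta(x)\neq0$ is active. Indeed $e$ lies in the ideal generated by $\theta(x)$, so some element $eb_1\theta(x)b_2e$ is nonzero, and after scaling it equals $e$. Then $b_2eb_1\theta(x)$ is a nonzero idempotent in $I\cap B\theta(x)$. Returning to \eqref{inactive}, we conclude that $b=\theta(c)$ satisfies $b^2=\lambda b$. Hence for $c_0=c/\lambda$ the element $g=\theta(c_0)$ equals $e_b$. In particular $g\in\Sep$ and $gBg=\C g\neq0$.

Define $\chi:A\rightarrow\C$ by $g\theta(x)g=\chi(x)g$. Then $\chi(xc_0y)=\chi(x)\chi(y)$. With the product $x*y=xc_0y$ the space $A$ is again a Fr\'echet algebra, as one sees by replacing each defining seminorm $\nu$ with $(1+\nu(c_0))\nu$. So $\chi$ is continuous by Theorem \ref{characters}. But there are $x_n\rightarrow0$ with $\theta(x_n)\rightarrow g$, and for these $\chi(x_n)\rightarrow1$, a contradiction.
\end{proof}

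\begin{proof}[Proof of Theorem \ref{spectral}] The seminorm $\nu(a)=\|\overline{\theta(a)}\|$ is continuous. By Lemma \ref{finite} the spectrum of $\theta(a)$ has only finitely many points in $\{z\in\C\mid|z|>\nu(a)\}$. The Riesz idempotent of such a point would be nonzero and would vanish in $B/\Sep$. By Proposition \ref{idempotent} there is no such point.
\end{proof}

\begin{corollary}\label{consequences} The following hold, whether or not the domain is commutative:
\begin{enumerate}[(a)]
\item A homomorphism with dense range from a Fr\'echet algebra to a unital Banach algebra whose maximal ideals intersect in zero is continuous. In particular, finite-dimensional irreducible representations of Fr\'echet algebras are continuous.
\item A homomorphism from a Fr\'echet algebra to a commutative semisimple Fr\'echet algebra is continuous.
\item A character of a complete locally multiplicatively convex algebra is bounded on bounded sets.
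\end{enumerate}
\end{corollary}

\begin{proof} For (a) we may adjoin an identity to the domain. Let $M$ be a maximal ideal of the target $B$. The separating space of the induced map to $B/M$ is a proper ideal by Proposition \ref{idempotent}, and so is zero. Hence the original separating space lies in every $M$, and the closed graph theorem applies. For (b), the continuous characters of the target separate its points \cite{M}, so the graph is closed by Theorem \ref{characters}.

For (c) we argue as in \cite{DF} and \cite{DE}. The series $\sum c_\omega\omega$ over nonempty words in noncommuting letters $X_1,X_2,\ldots$ for which $\sum|c_\omega|m^{\operatorname{length}(\omega)}<\infty$ for all $m\in\N$ form a Fr\'echet algebra, in which $(X_k)_k$ is bounded. Any bounded sequence $(u_k)_k$ in the given algebra defines a homomorphism with $X_k\mapsto u_k$. Its composition with a character $\chi$ is continuous by Theorem \ref{characters}, so $(\chi(u_k))_k$ is bounded.
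\end{proof}

\section{Conclusion}\label{conclusion}

Two sharper forms of the problem of Dixon and Esterle are not settled by Theorem \ref{empty}. The dimensions grow in our construction because each row of \eqref{array} keeps an unknown of its own at every stage. If $p_n$ does not tend to infinity then some value $p$ recurs infinitely often, and after composing maps one is in the following situation.

\begin{question} Is there, for some $p\geq2$, a sequence of entire maps $\C^p\rightarrow\C^p$ with empty inverse limit?
\end{question}

Our proof also gives no bound, in terms of $z_1$ alone, on the number of equations in \eqref{system} which can be satisfied. The depth at which a contradiction appears depends on which of the sets $D_j$, $D_j'$ contain the later unknowns $v_{i,1}$.

\begin{question} Can the maps in Theorem \ref{empty} be chosen so that $$\bigcap_{n\in\N}F_1\circ\cdots\circ F_n(\C^{p_{n+1}})=\emptyset\,?$$
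\end{question}

\noindent A decreasing sequence of Fatou--Bieberbach domains with empty intersection would answer both questions.

\appendix

\section{Families of Polynomial Automorphisms}

Here we prove the proposition needed for Lemma \ref{push}. It is a polynomial variant of \cite[Lemma 3.2]{FW}, and the decomposition into shears is that of Anders\'en--Lempert theory \cite{AL}. Let $\mathcal{G}$ be the set of families $\Theta=(\Theta_x)_{x\in\C^m}$ of bijections of $\C^2$ for which both $\Theta_x(u)$ and $\Theta_x^{-1}(u)$ are polynomial in $(x,u)$. This is a group under composition in the variable $u$.

\begin{proposition}\label{straighten} Let $Z_1,\ldots,Z_n\subseteq\C^m$ be pairwise disjoint nonempty compact convex sets whose union $Z$ is polynomially convex, and let $r_1,\ldots,r_n>0$. Suppose that $f:\C^m\rightarrow\C^2$ is a polynomial map with $|f|>r_j$ on $Z_j$ for each $j$. Then there is $\Theta\in\mathcal{G}$ such that
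\begin{enumerate}
\item $\Theta_x(f(x))=0$ for all $x\in\C^m$
\item $\Theta_x(u)$ has nonzero first coordinate whenever $x\in Z_j$ and $|u|\leq r_j$
\end{enumerate}
\end{proposition}

\begin{proof} Write $r(x)=r_j$ for $x\in Z_j$. Fix $0<\epsilon<1$ with $|f|>r+2\epsilon$ on $Z$, and let $c=(3+\max_jr_j,0)$.

We first join $f$ to $c$. Contract each $Z_j$ linearly to one of its points, and then move the value of $f$ at that point to $c$ within the connected set $\{u\mid|u|>r_j+2\epsilon\}$. This gives a homotopy of maps $h_t:Z\rightarrow\C^2$ from $f$ to $c$ such that $|h_t|>r+2\epsilon$ and $h_t$ is polynomial on each $Z_j$. Take a fine partition of $[0,1]$, approximate $h_t$ at the interior partition points using the Oka--Weil theorem, and interpolate linearly. We obtain polynomial maps $f_t:\C^m\rightarrow\C^2$ and a constant $K>0$ with $f_0=f$, $f_1=c$ and
$$|f_t|>r+\epsilon,\qquad|f_t-f_s|\leq K|t-s|\qquad\text{on }Z.$$

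Let $S=\{(x,u)\mid x\in Z,\ |u|\leq r(x)+\epsilon\}$. Call a pair $s\leq t$ in $[0,1]$ \emph{linked} if some $\Theta\in\mathcal{G}$ satisfies $\Theta_x(f_s(x))=f_t(x)$ for all $x\in\C^m$ and $|\Theta_x(u)-u|\leq\epsilon(t-s)$ on $S$. We claim that each $t_*\in[0,1]$ has a neighborhood in which every pair is linked.

Let $\Gamma$ be the graph of $f_{t_*}$ over $Z$, which is disjoint from $S$. The set $S$ is polynomially convex by Lemma \ref{shrink}, applied to the products of the $Z_j$ with a large bidisc. We check that $S\cup\Gamma$ is polynomially convex as well. Let $(x_0,u_0)\notin S\cup\Gamma$. If $x_0\notin Z$, a polynomial in $x$ separates this point from $S\cup\Gamma$. If $x_0\in Z$, some coordinate $g$ of the map $u-f_{t_*}(x)$ is nonzero at $(x_0,u_0)$, and some polynomial $q$ has $q(x_0,u_0)=1$ and $|q|<1$ on $S$. Since $g$ vanishes on $\Gamma$, the polynomial $gq^N$ separates for large $N$.

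Put $\eta=\epsilon/(6K)$. By the Oka--Weil theorem there are polynomials $H_1,H_2$ in $(x,u)$ which, together with their first derivatives, approximate $u_2$ and $-u_1$ respectively on $\Gamma$ and approximate $0$ on $S$. So we may arrange that the maps $V_i=(\partial H_i/\partial u_2,-\partial H_i/\partial u_1)$ satisfy
$$|V_i-e_i|<\eta\text{ on }\Gamma,\qquad|V_i|<\eta\text{ on }S,$$
where $e_1,e_2$ is the standard basis of $\C^2$. The powers $(u_1+\beta u_2)^k$, $\beta\in\C$, span the homogeneous polynomials of degree $k$ in $u$. Hence each $V_i$ is a finite sum of terms
$$Y(x,u)=q(x)(u_1+\beta u_2)^l\,(\beta,-1)$$
with $q$ a polynomial and $l\geq0$. For $\alpha\in\C$ the shear $u\mapsto u+\alpha Y(x,u)$ preserves $u_1+\beta u_2$, and so has inverse $u\mapsto u-\alpha Y(x,u)$. Given $a=(a_1,a_2)\in\C^2$, compose all these shears in a fixed order, with $\alpha=a_i$ for the terms of $V_i$. The result is a polynomial map $\Lambda(x,a,u)$, invertible in $u$ with polynomial inverse, such that
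$$\Lambda(x,a,u)=u+a_1V_1(x,u)+a_2V_2(x,u)+O(|a|^2)$$
as $a\rightarrow0$, uniformly for $(x,u)$ in compact sets.

For $s\leq t$ put $a(x)=f_t(x)-f_s(x)$ and $b(x)=f_t(x)-\Lambda(x,a(x),f_s(x))$. If $s$ and $t$ are close enough to $t_*$, then for $x\in Z$ we have $|V_i(x,f_s(x))-e_i|<\eta$, and the error term above is at most $\eta|a(x)|$ both on $S$ and at $(x,f_s(x))$. Therefore $|b(x)|\leq3\eta|a(x)|$ on $Z$ and $|\Lambda(x,a(x),u)-u|\leq3\eta|a(x)|$ on $S$. The family $\Theta_x(u)=\Lambda(x,a(x),u)+b(x)$ lies in $\mathcal{G}$, takes $f_s(x)$ to $f_t(x)$, and moves the points of $S$ by at most $6\eta K(t-s)=\epsilon(t-s)$. This proves the claim.

By compactness there is a partition $0=t_0<\cdots<t_N=1$ in which consecutive points are linked. Let $\Psi\in\mathcal{G}$ be the composition of the corresponding families, so that $\Psi_x(f(x))=c$ for all $x$. If $x\in Z$ and $|u|\leq r(x)$, then by induction the image of $u$ after $i$ steps has norm at most $r(x)+\epsilon t_i$, and so never leaves the fiber of $S$ over $x$. Thus $|\Psi_x(u)|\leq r(x)+\epsilon<|c|$, and $\Theta_x(u)=\Psi_x(u)-c$ satisfies (1) and (2).
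\end{proof}

\end{document}
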